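\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\gep}{\varepsilon}
\newcommand{\Tr}{T_{\rm rel}}

\begin{document}

\begin{abstract}
We study the heat-bath dynamics of the Ising ferromagnet on $\Z^2$ with independent, identically distributed, bounded and non-constant couplings. We prove that whenever the surface tension is positive, the relaxation time in a box of side $L$ almost surely grows faster than every power of $L$, for all boundary conditions. Thus arbitrarily weak disorder destroys the polynomial mixing of the pure model with plus boundary condition. Unless the Wulff shape is a square, and in particular for weak disorder, we also show that a minus droplet of side $L$ loses only a vanishing fraction of its area in polynomial time. The activation energy of a domain wall is therefore more than logarithmic in its size, in agreement with the prediction of Huse and Henley.
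\end{abstract}

\title[Metastable droplets in a random ferromagnet]{Weak bond disorder destroys polynomial mixing in the planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the time that a droplet takes to disappear from a two-dimensional ferromagnet with impurities. In a pure magnet, the wall of a droplet of radius $L$ moves inwards at a speed proportional to its curvature, and the predicted lifetime is of order $L^2$ \cite{Lif62}. Impurities create places where the wall is cheaper than usual. A wall lying in such a place must raise its free energy before it can move on, while the force that pushes it is only of order $1/L$.

\medskip

The standard model for this situation is the random-bond Ising model. We place the spins on the faces of $\Z^2$, so that walls are made of edges. Let $\Lambda_L$ and $G_L$ be the sets of faces and of edges contained in $[-L,L]^2$. Given $\beta>0$ and couplings $J_e\ge0$, the Gibbs measure on $\{-1,1\}^{\Lambda_L}$ is
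\begin{equation}
\pi_L^\xi(\sigma)\propto\exp\Big(\beta\sum_{e\in G_L}J_e\,\sigma_{f(e)}\sigma_{f'(e)}\Big).
\end{equation}
Here $f(e)$ and $f'(e)$ are the faces separated by $e$, and the spins outside $\Lambda_L$ are given by a boundary condition $\xi$ with values in $[-1,1]$. We write $\pi_L$ when $\xi\equiv+1$. Under $\bbP$, the $J_e$ are i.i.d., bounded and not almost surely constant. The value $0$ is allowed, so bond dilution is included.

\medskip

For the pure model with plus boundary condition, the mixing time is now known to be polynomial at all $\beta>\beta_c=\frac12\log(1+\sqrt2)$. This was proved by Ganguly and Gheissari \cite{GG26}, after the bounds of \cite{MT10,LMST13}.

For the disordered model there are two competing predictions. Huse and Henley \cite{HH85} argued that a wall of size $L$ faces barriers of order $L^{1/4}$, so that its motion is slower than any power of time. Paul, Puri and Rieger \cite{PPR04} concluded from simulations that the barriers are of order $\log L$. This would give lifetimes $L^z$, with a finite exponent depending on temperature and disorder. Later simulations favor the first scenario; see \cite{Cor15} for an account of the debate.

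The closest rigorous result is due to Wouts \cite{Wou12}. He considered droplets whose boundary lies along a rare closed curve of reduced surface tension, and bounded the relaxation time from below by $L^{\kappa-o(1)}$. The exponent $\kappa$ is given by a variational formula, and he showed that $\kappa\ge c\beta$ for dilute models at low temperature. To our knowledge, no superpolynomial bound was known under plus boundary condition.

\medskip

We prove that there is no finite exponent. Informally, our results are the following.
\begin{enumerate}[(a)]
\item Whenever the surface tension is positive, no boundary condition gives a polynomial relaxation time (Theorem \ref{th:main1}).
\item Apart from a degenerate case, which cannot occur for weak disorder, the slowdown affects the bulk of the system. A box started from the minus configuration stays in the minus phase on all polynomial time scales, despite a plus boundary (Theorem \ref{th:main2}).
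\end{enumerate}
The model is not exactly solvable, and we assume neither curvature nor smoothness of its surface tension. We do not obtain the exponent $1/4$, and we do not treat coarsening from a random initial state.

\section{Model and results}

\subsection{Statics: the cost of a domain wall}

Set $w_e:=e^{-2\beta J_e}$, so that $w_e\in[w_*,1]$ for some $w_*>0$. For a finite edge set $G$ and a vertex set $A$, let
\[
Z_G(A):=\sum_{\eta\subset G:\ \partial\eta=A}\ \prod_{e\in\eta}w_e,
\qquad
g_G(x,y):=\frac{Z_G(\{x\}\triangle\{y\})}{Z_G(\emptyset)},
\]
where $\partial\eta$ is the set of vertices of odd degree in $\eta$. Under $\pi_L$, the edges separating opposite spins form an even subgraph $\eta$ of $G_L$, with probability proportional to $\prod_{e\in\eta}w_e$. Thus $g_G(x,y)$ is the weight of a wall from $x$ to $y$.

It is also the two-point function of the dual Ising model, whose couplings $K_e$ satisfy $\tanh K_e=w_e$. By Griffiths' inequalities, $g_G$ is non-decreasing in $G$ and in $w$, and $g_G(x,z)\ge g_G(x,y)g_G(y,z)$. We define $g_G$ for infinite $G$ by monotone limits, and drop the index for the whole lattice. Then
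\[
T(x,y):=-\log g(x,y)
\]
is a stationary pseudo-metric, bounded by $|x-y|_1\log(1/w_*)$. We extend it to $\R^2$ by rounding to a nearest vertex. The \emph{surface tension} and the \emph{Wulff shape} are
\begin{equation}
\tau(x):=\lim_{n\to\infty}\frac{\bbE\, T(0,nx)}n,
\qquad
W:=\{p\in\R^2\ |\ \forall x,\ p\cdot x\le\tau(x)\}.
\end{equation}
The function $\tau$ is a seminorm with the symmetries of the lattice, so it either vanishes or is a norm. Throughout the paper we assume that
\begin{equation}\tag{H}\label{H}
\tau\not\equiv0.
\end{equation}

By comparison with the pure model, \eqref{H} holds if $\beta\operatorname{ess\,inf}J_e>\beta_c$. It also holds if $\bbE[2w_e/(1+w_e)]<1/2$, because the averaged random-cluster measure of Section \ref{ss:tools} is then dominated by subcritical Bernoulli percolation. This covers all large $\beta$ when $\bbP(J_e=0)<1/2$, which is the condition for an ordered phase to exist.

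The lower deviations of $T$ are described by
\begin{equation}
\tau_\theta(x):=\lim_{n\to\infty}-\frac1{\theta n}\log\bbE\big[g(0,nx)^\theta\big],\qquad\theta>0.
\end{equation}
By Harris' inequality, $x\mapsto-\log\bbE[g(0,x)^\theta]$ is subadditive on $\Z^2$. Hence $\tau_\theta$ exists, is a seminorm, and satisfies
\begin{equation}\label{e:sub}
\bbE[g(0,x)^\theta]\le e^{-\theta\tau_\theta(x)},\qquad x\in\Z^2.
\end{equation}
By Jensen's inequality, $\tau_\theta$ is non-increasing in $\theta$ and at most $\tau$.

\begin{proposition}\label{p:strict}
For every $\theta>0$ and $x\ne0$ we have $\tau_\theta(x)<\tau(x)$.
\end{proposition}

This inequality was obtained in \cite{Wou09} for a class of laws, at temperatures below a threshold depending on $\theta$. We need it at fixed temperature and arbitrarily small $\theta$.

\subsection{Dynamics}

Each face of $\Lambda_L$ is updated at rate one, by resampling its spin from $\pi_L^\xi$ conditioned on the other spins. The relaxation time is the inverse spectral gap,
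\begin{equation}
\Tr(L,\xi):=\max_{\Phi}\frac{\operatorname{Var}_{\pi_L^\xi}(\Phi)}{\sum_{f\in\Lambda_L}\pi_L^\xi[\operatorname{Var}_f(\Phi)]},
\end{equation}
where $\operatorname{Var}_f$ is the variance given all spins but $\sigma_f$. The mixing time is at least $(\log2)\Tr$. We write $\bE^\pm$ for the expectation for the dynamics started from the constant configuration $\pm1$. The dynamics is monotone in the initial and boundary conditions.

Let $m_f:=\lim_L\pi_L(\sigma_f)$ be the magnetization of $f$ in the plus phase, and set $m^*:=\bbE[m_f]$. We will see in Section \ref{s:final} that \eqref{H} implies $m^*>0$.

\subsection{The metastable states}

Proposition \ref{p:strict} produces segments, which we call \emph{grooves}, along which a wall saves a free energy of order $\ell$ and which have probability $e^{-O(\theta\ell)}$. A region of size $R=e^{3\theta\ell}$ therefore contains grooves with any of finitely many prescribed orientations, near any prescribed macroscopic position.

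We select one groove near each vertex of a convex polygon of size $R$, tangent to the polygon. When the polygon has enough sides, a wall through these grooves loses more by leaving one of them than it gains by cutting the corner slightly. The resulting activation energy is of order $\ell$, that is $\theta^{-1}\log R$.

The number of sides may have to be very large when $\theta$ is small. This costs nothing in probability, because the grooves are far apart and each is found separately. It does force us to control $T$ with precision $o(\log R)$ over distances of order $R$. Such control is available for the \emph{increments} of $T$ near typical points, and that is enough.

\subsection{The main results}

\begin{theorem}\label{th:main1}
Assume \eqref{H}. Then $\bbP$-almost surely
\[
\lim_{L\to\infty}\ \inf_\xi\frac{\log\Tr(L,\xi)}{\log L}=\infty .
\]
\end{theorem}

\begin{theorem}\label{th:main2}
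Assume \eqref{H}, and that $W$ is not a square. For the dynamics in $\Lambda_L$ with plus boundary condition and every $a>0$,
\[
\lim_{L\to\infty}\bbE\,\bE^-\Big[\frac1{|\Lambda_L|}\sum_{f\in\Lambda_L}\sigma_f(L^a)\Big]=-m^*.
\]
\end{theorem}

At equilibrium, the averaged magnetization in Theorem \ref{th:main2} is at least $+m^*$.

\begin{remark}
Fix $\beta>\beta_c$ and let $J_e$ take values in $[1-\delta,1+\delta]$. Then $\tau$ lies between the surface tensions of the pure model at $\beta(1-\delta)$ and $\beta(1+\delta)$. The pure surface tension is continuous in $\beta$ and has a strictly convex unit ball (see \cite{PV99}). Hence both theorems apply for all small $\delta>0$.
\end{remark}

\section{Technical preliminaries}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Correlation inequalities and exponential decay}\label{ss:tools}

Let $\phi_G$ be the free random-cluster measure on $G$ with cluster weight $2$ and edge parameters $2w_e/(1+w_e)$, and let $\phi$ be its infinite-volume limit. We refer to \cite{Gri06} for its basic properties. We have $g_G(x,y)=\phi_G(x\leftrightarrow y)$, and each edge $e$ is open with conditional probability at least $w_e$.

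By duality and the Edwards--Sokal coupling, $\pi_L$ is obtained from $\phi_{G_L}$ as follows. Join two adjacent faces when the edge between them is not open. Give the sign $+$ to the unbounded cluster of faces, and independent fair signs to the others. Likewise, $m_f$ is the $\phi$-probability that the cluster of faces containing $f$ is infinite.

We use the Simon--Lieb inequality \cite{Lie80} in the following form. If $H\subset G$ and $D$ is the set of endpoints of the edges of $G\setminus H$, then
\begin{equation}\label{e:SL}
g_G(x,y)\le\sum_{u\in D\cup\{y\}}g_H(x,u)\,g_G(u,y).
\end{equation}
It holds on any graph. Applying it after wiring the boundary of a box $B$, we get for $x\in B$ and any boundary condition on $B$
\begin{equation}\label{e:wired}
\phi_B^{\rm b.c.}(x\leftrightarrow\partial B)\le\sum_{u\in\partial B}g(x,u).
\end{equation}

We also use the shape theorem in its uniform version: almost surely,
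\begin{equation}\label{e:shape}
\sup_{|x|,|y|\le n}|T(x,y)-\tau(y-x)|=o(n).
\end{equation}
For $x=0$ this follows from Kingman's theorem and the Lipschitz bound on $T$. Given $\delta>0$, there is then $K$ such that a positive density of vertices $x$ satisfy $|T(x,y)-\tau(y-x)|\le K+\delta|y-x|$ for all $y$. By the ergodic theorem, every point of the disc of radius $n$ is within $o(n)$ of such a vertex. This gives \eqref{e:shape}.

\begin{lemma}\label{l:decay}
Let $\cC_0$ be the open cluster of the origin. Then $\bbE\,\phi(|\cC_0|\ge k)\le Ce^{-ck}$. In particular $\bbE\, g(0,x)\le Ce^{-c|x|}$.
\end{lemma}

\begin{proof}
Let $q_n$ be the averaged probability that $[-n,n]^2$ is connected to the boundary of $[-2n,2n]^2$, under the wired measure on the larger box. By \eqref{e:wired}, \eqref{e:shape}, \eqref{H} and dominated convergence, $q_n\to0$.

Tile the plane by translates of $[-n,n]^2$. If $|\cC_0|\ge k>(4n+1)^2$, then $\cC_0$ meets a connected set of at least $k/(2n+1)^2$ tiles, and the translated crossing event occurs for each. Among any $j$ tiles, at least $j/9$ have pairwise disjoint doubles. By comparison of boundary conditions and independence of the weights, $j$ given crossings have averaged probability at most $q_n^{j/9}$. There are at most $C^j$ connected sets of $j$ tiles containing the central one, with $C$ independent of $n$. We conclude by taking $n$ large.
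\end{proof}

A \emph{loop} of an even subgraph $\eta$ is an oriented closed trail in $\eta$ which turns right at every vertex of degree four in $\eta$. The next bound is a version of the random-line inequality of \cite{Aiz82,PV99}. We prove it in Appendix \ref{s:loops}.

\begin{lemma}\label{l:loop}
Let $\eta$ be an even subgraph of a finite edge set, chosen with probability proportional to $\prod_{e\in\eta}w_e$. The probability that some loop of $\eta$ visits $z_1,\dots,z_k$ in this cyclic order is at most $4\cdot3^k\prod_{j=1}^kg(z_j,z_{j+1})$, where $z_{k+1}=z_1$.
\end{lemma}

\subsection{Proof of Proposition \ref{p:strict}}

We combine fractional moments, coarse graining and a change of measure, a scheme developed for polymers in \cite{CV06,Lac10,Lac14}. Perturbing the disorder in a tube goes back to \cite{WA90}. Since we have no bound on the wandering of the wall, the tubes are supplied by the deterministic Lemma \ref{l:tubes}. The change of measure is contained in the following estimate.

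\begin{lemma}\label{l:tilt}
There is $c_0\in(0,1]$ such that for every finite edge set $U$, every $x$ and all $\theta,s\in(0,1/2]$,
\[
\bbE\big[g_U(0,x)^\theta\big]\le e^{s^2|U|/2}\ \bbE\big[g_U(0,x)^{2\theta e^{c_0s}}\big]^{1/2}.
\]
\end{lemma}

We first use the lemma, and prove it afterwards.

\begin{proof}[Proof of Proposition \ref{p:strict}]
Suppose that equality holds for some exponent and some unit vector $t$. By monotonicity there is $\theta\le1/2$ such that $\tau_{\theta'}(t)=\tau(t)$ for all $\theta'\le4\theta$.

Set $x=nt$ and $k=Kn$. Since $g(0,x)\ge e^{-Cn}$, Lemma \ref{l:decay} allows us to fix an integer $K$ such that $\phi(|\cC_0|>k)\le g(0,x)/2$ with probability tending to one.

Let $B$ be a large integer and let $(\cU_j)_{0\le j<B^2}$ be the families given by Lemma \ref{l:tubes}. The $\phi$-probability that $0\leftrightarrow x$ and that all edges incident to $\cC_0$ lie in $U$ is at most $g_U(0,x)$. Indeed, after revealing the clusters of the endpoints of edges outside $U$, one is left with a free measure on a subset of $U$. So with probability tending to one, $g(0,x)\le2\sum_j\sum_{U\in\cU_j}g_U(0,x)$. With \eqref{e:shape} this yields
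\begin{equation}\label{e:lowmom}
\sum_{j<B^2}\sum_{U\in\cU_j}\bbE[g_U(0,x)^\theta]\ge e^{-\theta\tau(t)n-o(n)}.
\end{equation}

For $U\in\cU_j$ we apply Lemma \ref{l:tilt} with $s=s_0B^{-j}$. We then use $g_U\le g$, \eqref{e:sub}, and $e^{c_0s}\ge1+c_0s$. The sum over $\cU_j$ is at most
\[
C\exp\Big(-\theta\tau(t)n+nB^{-j}\Big[CK\frac{\log B}B+CKs_0^2-c_0\theta\tau(t)s_0\Big]\Big),
\]
with $C$ independent of $B$ and $s_0$. The bracket is negative if we take first $s_0$ small and then $B$ large. This contradicts \eqref{e:lowmom} as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tilt}]
Write $g_U$ for $g_U(0,x)$, which we may assume positive. We claim that
\begin{equation}\label{e:infl}
\sum_{e\in U}\frac{\partial\log g_U}{\partial w_e}\ge-w_*\log g_U.
\end{equation}
By continuity we can suppose that all $w_e<1$. Set $\phi':=\phi_U(\cdot\,|\,0\leftrightarrow x)$. Differentiating the random-cluster weights gives
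\[
\frac{\partial\log g_U}{\partial w_e}=\frac{\phi'(\omega_e)-\phi_U(\omega_e)}{w_e(1-w_e)}\ge\phi'(\omega_e)-\phi_U(\omega_e)\ge0.
\]
Order the edges. Let $q_e$ and $q'_e$ be the conditional probabilities that $e$ is open given the earlier edges, under $\phi_U$ and $\phi'$ respectively. By the FKG inequality $q'_e\ge q_e\ge w_*$. Also $q_e$ is an increasing function of $\omega$, so $\phi'[q_e]\ge\phi_U(\omega_e)$. The chain rule for relative entropy gives
\[
-\log g_U=H(\phi'|\phi_U)\le\sum_e\phi'\Big[q'_e\log\frac{q'_e}{q_e}\Big]
\le\sum_e\frac{\phi'[q'_e-q_e]}{w_*}\le\sum_e\frac{\phi'(\omega_e)-\phi_U(\omega_e)}{w_*},
\]
which proves \eqref{e:infl}.

Let $\bbP_s$ have density $\prod_{e\in U}(1+s(w_e-\bbE w_e))$ with respect to $\bbP$, and set $\Psi(s,\theta):=\bbE_s[g_U^\theta]$ for $\theta\le1$. Then $\partial_s\Psi=\sum_e\bbE_s[\operatorname{Cov}_e(w_e,g_U^\theta)]$, where the covariance is taken over $w_e$ alone, under its original law.

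As a function of $w_e$, $g_U$ is a ratio of two affine functions with non-negative coefficients. Hence $\partial g_U^\theta/\partial w_e$ varies by a factor at most $w_*^{-3}$ over $[w_*,1]$. The covariance is at least $\operatorname{Var}(w_e)$ times the minimum of this derivative. With $c_0:=w_*^4\operatorname{Var}(w_e)>0$, we obtain from \eqref{e:infl}
\[
\partial_s\Psi\ge c_0\theta\,\bbE_s[-g_U^\theta\log g_U]=-c_0\theta\,\partial_\theta\Psi .
\]
Thus $s\mapsto\Psi(s,\theta e^{c_0s})$ is non-decreasing. The density of $\bbP_s$ has second moment at most $e^{s^2|U|}$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Construction of the grooves}

We call a direction \emph{rational} if it contains a non-zero point of $\Z^2$.

\begin{lemma}\label{l:groove}
For every $\theta\in(0,1)$ there is $\gep_0>0$ with the following property. For every unit vector $t$ with rational direction, there exist
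\begin{itemize}
\item numbers $\gep\ge\gep_0$ and $\mu\in[0,\tau(t)-\gep]$, and a positive multiple $u\in\Z^2$ of $t$,
\item a finite edge set $U$ whose translates $U+ku$, $k\in\Z$, are disjoint,
\item an increasing event $\cG$, depending on $(w_e)_{e\in U}$, with $\bbP(\cG)\ge e^{-\theta\gep|u|}$,
\end{itemize}
such that, conditionally on the translates of $\cG$ by $ku$ for $|k|\le n$,
\begin{equation}\label{e:LLN}
\frac1n\max_{|k|,|k'|\le n}\big|T(ku,k'u)-\mu|ku-k'u|\big|\to0\quad\text{in probability.}
\end{equation}
\end{lemma}

\begin{proof}
Set $\theta'=\theta/2$. By Proposition \ref{p:strict} and continuity, $\tau-\tau_{\theta'}\ge3\gep_1$ on the unit circle, for some $\gep_1>0$.

Let $x\in\Z^2$ be a large multiple of $t$, let $K\ge4$ be an integer, and set $u=Kx$. Let $U$ consist of the edges in the disc of radius $K|x|/3$ about $0$. As in the proof of Proposition \ref{p:strict}, $g(0,x)\le g_U(0,x)+\phi(|\cC_0|\ge K|x|/4)$. By Lemma \ref{l:decay} we can fix $K$, independently of $t$, so that the $\theta'$-moment of the last term is $o(e^{-\theta'\tau(x)})$. Then $Y:=\tau(x)+\log g_U(0,x)$ satisfies $\bbE[e^{\theta'Y}]\ge e^{2\theta'\gep_1|x|}$ for large $x$.

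It follows that $\bbP(Y\ge y)\ge e^{-\theta'y}$ for some $y\ge\gep_1|x|$. Otherwise, as $Y\le\tau(x)$, the expectation would be at most $e^{\theta'\gep_1|x|}+\theta'\tau(x)$. We set
\[
\cG:=\{Y\ge y\},\qquad\gep:=\frac{y}{2|u|}\ge\frac{\gep_1}{2K}=:\gep_0 .
\]

Let $\hat\bbP$ be the law obtained by conditioning every block $U+ku$, $k\in\Z$, on the translate of $\cG$. It is ergodic under translation by $u$, and dominates $\bbP$ by Harris' inequality. By Kingman's theorem, $T(0,ku)/|ku|$ converges under $\hat\bbP$ to a constant $\mu$. For large $x$,
\[
\mu|u|\le\hat\bbE\, T(0,u)\le\tau(x)-y+\bbE\, T(x,Kx)\le\tau(u)-y/2,
\]
so $\mu\le\tau(t)-\gep$. Stationarity and the Lipschitz bound give \eqref{e:LLN} under $\hat\bbP$.

Conditioning fewer blocks makes $T$ stochastically larger, which proves the lower bound in \eqref{e:LLN}. For the upper bound, fix $\delta>0$, and choose $k$ and a finite $G$ such that $\hat\bbE[-\log g_G(0,ku)]\le(\mu+\delta)|ku|$. The translates of this variable by multiples of $ku$ are bounded and finitely dependent. Those between $-nu$ and $nu$, apart from a bounded number at the ends, have the same joint law under both conditionings. The law of large numbers and the triangle inequality give the result.
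\end{proof}

\subsection{Increments of the cost near typical endpoints}

The next proof averages increments along a line, as is done in first-passage percolation \cite{GM05,Hof08,DH14}. A maximal inequality gives control on all scales at once.

\begin{lemma}\label{l:lin}
Suppose that $\tau$ is differentiable at $a'-a$, with gradient $p$. Let $\ell\to\infty$ and $R/\ell\to\infty$, and let $\alpha=\alpha(\ell)$ tend to zero sufficiently slowly. Let $X$ and $X'$ be uniform in the discs of radius $\alpha R$ about $Ra$ and $Ra'$, independent of each other and of $w$. For every $\delta>0$, with probability tending to one, all $x,x'\in\R^2$ satisfy
\begin{align}
|T(X+x,X+x')-\tau(x'-x)|&\le\delta(\ell+|x|+|x'|),\label{e:lin1}\\
T(X+x,X'+x')-T(X,X')-p\cdot(x'-x)&\ge-\delta(\ell+|x|+|x'|),\label{e:lin2}
\end{align}
and the left-hand side of \eqref{e:lin2} is at most $\delta\ell$ when $|x|,|x'|\le\ell/\delta$.
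\end{lemma}

\begin{proof}
The bound \eqref{e:lin1}, at $X$ and at $X'$, follows from \eqref{e:shape} and stationarity. Let $v$ be the unit vector along $a'-a$, and set
\[
n:=\lfloor\alpha^2R/\ell\rfloor,\quad\Phi_k:=T(X-k\ell v,X'+k\ell v),\quad Y_k:=2\tau(v)-\frac{\Phi_{k+1}-\Phi_k}\ell .
\]
We let $\alpha$ decrease so slowly that $n\to\infty$, and that the relative error in \eqref{e:shape} at scales larger than $R$ is $o(\alpha^2)$ in probability. All subgradients of $\tau$ at $X'-X$ converge to $p$, and $p\cdot v=\tau(v)$. So by convexity and \eqref{e:shape}, with probability tending to one,
\begin{equation}\label{e:Phi}
\Phi_k-\Phi_0\ge2k\ell\,(\tau(v)-o(1))
\end{equation}
uniformly in $k\ge n$. We extend this to all $k\ge0$.

For $|k|\le2n$, replacing $(X,X')$ by $(X-k\ell v,X'+k\ell v)$ changes its law by $O(\alpha)$ in total variation. The same is therefore true of shifting the bounded sequence $Y$ by $k$. The negative part of $Y_0$ tends to zero in probability, by the triangle inequality and \eqref{e:lin1}. The case $k=n$ of \eqref{e:Phi} gives $\bbE Y_0\le o(1)$. Hence $\bbE|Y_k|\to0$ uniformly in $|k|\le2n$.

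By the Hardy--Littlewood inequality, for $\delta'>0$ the number of $j\in[0,n)$ such that
\[
\max_{1\le k\le n}\frac1k\sum_{i=j}^{j+k-1}|Y_i|>\delta'
\]
is at most $(C/\delta')\sum_{0\le i<2n}|Y_i|$, which has mean $o(n)$. By approximate shift invariance, $j=0$ has this property with probability $o(1)$. This proves \eqref{e:Phi} for all $k\ge0$.

Now set $s=\ell+|x|+|x'|$, fix a large $K$, and choose $k$ with $k\ell\in[Ks,(K+1)s]$. The triangle inequality and \eqref{e:lin1} give
\[
\Phi_k\le\tau(k\ell v+x)+T(X+x,X'+x')+\tau(k\ell v-x')+o(s).
\]
By differentiability, for large $K$ the two terms involving $\tau$ add up to at most $2k\ell\tau(v)+p\cdot(x-x')+\delta s/2$. Together with \eqref{e:Phi} this proves \eqref{e:lin2}.

Finally, for fixed $k$ we have $\Phi_{-k}=\Phi_0-2k\ell\tau(v)+o(\ell)$ in probability. For $|x|,|x'|\le\ell/\delta$,
\[
T(X+x,X'+x')\le\tau(k\ell v-x)+\Phi_{-k}+\tau(k\ell v+x')+o(\ell).
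\]
Taking $k$ large and using differentiability again gives the last assertion.
\end{proof}

\section{A bottleneck for the dynamics}

Faces are adjacent when they share an edge. Consider configurations in $\Lambda_N$ with plus boundary condition, and let $\cP$ be the cluster of plus faces which contains the exterior of $\Lambda_N$. For a connected set $S\subset\Lambda_N$, set
\[
\cA:=\{\sigma\ |\ \cP\cap S=\emptyset\},\qquad
\partial\cA:=\{\sigma\in\cA\ |\ \text{some spin flip leads out of }\cA\}.
\]
Given $c_1>0$, we call $\Lambda_N$ an \emph{$\ell$-trap} if there is such a set $S$, containing the face $[0,1]^2$ and of diameter at least $\ell$, for which
\begin{equation}\label{e:trap}
\pi_N(\partial\cA)\le e^{-c_1\ell}\,\pi_N(\cA).
\end{equation}
This property depends only on the couplings in $G_N$.

\begin{proposition}\label{p:trap}
There exist $c_1,\theta_0>0$ such that, for every $\theta\in(0,\theta_0)$ and all large $\ell$, there is $N=N(\ell)\le e^{4\theta\ell}$ with
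\[
\bbP(\Lambda_N\text{ is an $\ell$-trap})\ge e^{-17\theta\ell}.
\]
If $W$ is not a square, this probability tends to one as $\ell\to\infty$.
\end{proposition}

The essential point is that $c_1$ does not depend on $\theta$. In the rest of this section $\theta$ is fixed, $\gep_0$ is given by Lemma \ref{l:groove}, and $\ell\to\infty$. Unnumbered constants may depend on $\theta$. We set
\[
\bar\tau:=\max_{|x|=1}\tau(x),\qquad r:=\ell/(10\bar\tau),
\]
and write $x^\perp$ for the rotation of $x$ by $\pi/2$.

\subsection{The shape of the droplet}

\begin{lemma}\label{l:poly}
There is a convex polygon, invariant under rotation by $\pi/2$, whose vertices $a_1,\dots,a_M$ (in counterclockwise order, indexed modulo $M$) have rational directions and satisfy the following. With $\bar\nu_j:=a_j/|a_j|$ and $\bar t_j:=\bar\nu_j^\perp$,
\begin{enumerate}[(i)]
\item $\tau$ is differentiable at $a_{j+1}-a_j$, with gradient $p_j$;
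\item $(p_{j-1}-p_j)\cdot\bar\nu_j>0$, and $a_k\cdot\bar\nu_j<|a_j|$ for $k\ne j$;
\item for $p\in\{p_{j-1},p_j\}$ we have $p\cdot\bar t_j>\tau(\bar t_j)-\gep_0/2$ and $|p\cdot\bar\nu_j|\le p\cdot\bar t_j$. The last inequality is strict if $W$ is not a square.
\end{enumerate}
\end{lemma}

\begin{proof}
If $W$ is a square, let $a_1,\dots,a_4$ be the unit normals to its sides. By symmetry they lie on the axes or on the diagonals. Then $\tau(x)=\tau(a_1)(|x\cdot a_1|+|x\cdot a_2|)$ and $p_j=\tau(a_1)(a_{j+1}-a_j)$, and (i)--(iii) are immediate.

Suppose that $W$ is not a square. If $p$ is a subgradient of $\tau$ at a unit vector $v$, then $\pm p^\perp\in W$, so $|p^\perp\cdot v|\le p\cdot v$. Equality would put one side of the square with vertices $\pm p,\pm p^\perp$ in $\partial W$, and then all four by symmetry. By compactness, the angle between $p$ and $v$ is thus bounded by a constant smaller than $\pi/4$.

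Take a fine set of rational directions, invariant under rotation by $\pi/2$, and inscribe the corresponding polygon in the unit circle. The norm $\tau$ is differentiable outside a countable set of directions. After a small, generic and symmetric perturbation of the radii, (i) holds, and so does the second part of (ii). Each side is nearly parallel to the vectors $\bar t$ at its endpoints, which gives (iii).

Next we delete the vertices at which the two gradients agree. A new side is a sum of old sides with a common gradient $p$, and $\tau$ is additive along them. A subgradient at the new side is thus a subgradient at each old one, and equals $p$. So (i) and (iii) are preserved. At a remaining vertex, with old sides $v,v'$ and gradients $p\ne p'$, the vector $\bar\nu$ is a positive combination of $v$ and $-v'$. Differentiability gives $(p-p')\cdot v>0>(p-p')\cdot v'$, and (ii) follows.
\end{proof}

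\subsection{Planting the grooves}

We choose a scale $R$ and centers $X_j$ as follows.
\begin{itemize}
\item If $W$ is not a square, $R:=e^{3\theta\ell}$. The $X_j$ are independent and uniform in the discs of radius $\alpha R$ about $Ra_j$, with $\alpha\ge1/\ell$ as in Lemma \ref{l:lin}. We set $s(x):=\ell+|x|$.
\item If $W$ is a square, $X_j:=Ra_j$, and $R/\ell\to\infty$ so slowly that $R\le\ell^2$ and the error in \eqref{e:shape} at scales $O(R)$ is $o(\ell)$ in probability. We set $s(x):=\ell$.
\end{itemize}
In the second case the droplet is a rare defect, much like those of \cite{Wou12}. In both cases $N:=\lceil C_0R\rceil$, where $C_0$ is large enough that the $\tau$-distance from each $X_j$ to the boundary of $[-N,N]^2$ exceeds $\tau(X_{j+1}-X_j)+2R$.

Apply Lemma \ref{l:groove} to $\bar t_j$, obtaining $\gep_j,\mu_j,u_j,U_j,\cG_j$, and set $\ell_j:=2\ell/\gep_j$. \emph{Groove $j$} is the union of the blocks $U_j+ku_j$ with $|ku_j|\le\ell_j$, translated to the vertex nearest to $X_j$. It has $O(\ell)$ edges. The corresponding translates of $\cG_j$ all occur with probability $\rho_j\ge ce^{-4\theta\ell}$.

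Let $w^0$ have law $\bbP$ and be independent of the centers. We obtain $w$ from $w^0$ by giving each block of each groove its conditional law. Since the $\cG_j$ are increasing, this can be done with $w\ge w^0$. Call $\tilde\bbP$ the joint law. We write $T_0,g_0$ for the quantities computed with $w^0$, and $T,g$ for those computed with $w$.

\begin{lemma}\label{l:transfer}
Consider events depending only on $w$ whose $\tilde\bbP$-probability tends to one. Their $\bbP$-probability is at least $ce^{-16\theta\ell}$ for large $\ell$, and it tends to one if $W$ is not a square.
\end{lemma}

\begin{proof}
If $W$ is a square, the law of $w$ is $\bbP$ conditioned on an event of probability $\rho_1\rho_2\rho_3\rho_4$. Otherwise its density is a product of $M$ independent factors of mean one. The $j$-th factor is $\rho_j^{-1}$ times the indicator that all blocks of groove $j$ satisfy their events, averaged over $X_j$. Two independent positions of this groove overlap with probability $O(\ell^2/(\alpha R)^2)$. The factor thus has variance $O(\ell^4e^{-2\theta\ell})$, and the density tends to one in $L^2(\bbP)$.
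\end{proof}

Set $D_j:=T_0(X_j,X_{j+1})$. There is $\delta=\delta(\ell)\to0$ such that, with $\tilde\bbP$-probability tending to one, the following estimates hold for all points of $[-N,N]^2$.
\begin{itemize}
\item[(E1)] $|T_0(X_j+x,X_j+x')-\tau(x'-x)|\le\delta(s(x)+s(x'))$.
\item[(E2)] $T_0(X_j+x,X_{j+1}+x')\ge D_j+p_j\cdot(x'-x)-\delta(s(x)+s(x'))$, with equality up to $o(\ell)$ when $x,x'=O(\ell)$.
\item[(E3)] $T_0-C\ell\le T\le T_0$. In particular $T(x,y)=\tau(y-x)+o(R)$.
\item[(E4)] $|T(u,u')-\mu_j|u-u'||\le\delta\ell$ for vertices $u,u'$ of groove $j$.
\end{itemize}
Indeed, (E1) and (E2) come from Lemma \ref{l:lin}, or directly from the choice of $R$ if $W$ is a square. Changing one weight changes $g$ by a factor at most $1/w_*$, which gives (E3). If groove $j$ is planted alone, (E4) is \eqref{e:LLN}. By \eqref{e:SL} and (E3), the other grooves add at most $e^{-cR}$ to $g(u,u')\ge e^{-C\ell}$, which is negligible.

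We also use the following property.
\begin{itemize}
\item[(E5)] $g(x,y)\le e^{-c_2\ell}$ for all vertices $x,y\in[-N,N]^2$ with $|x-y|\ge r/5$.
\end{itemize}
By Lemma \ref{l:decay}, there is $c_2>0$ independent of $\theta$ such that (E5) fails with $\bbP$-probability at most $CN^4e^{-c_2\ell}$. We set $c_1:=\min(1/4,c_2)$ and $\theta_0:=c_1/40$. Then $N\le e^{4\theta\ell}$ for large $\ell$, and this failure probability is $o(e^{-17\theta\ell})$.

To prove Proposition \ref{p:trap}, it now suffices to show that (E1)--(E5) imply that $\Lambda_N$ is an $\ell$-trap. One then applies Lemma \ref{l:transfer} to the event that either (E5) fails or $\Lambda_N$ is an $\ell$-trap. From now on we assume (E1)--(E5), and the argument is deterministic.

\subsection{Activation energy at one corner}

Set $\nu_j:=X_j/|X_j|$ and $t_j:=\nu_j^\perp$. These vectors converge to $\bar\nu_j$ and $\bar t_j$, and equal them if $W$ is a square. In this subsection we fix $j$, drop it from most of the notation, and take $X_j$ as origin. We write $x_t=x\cdot t$ and $x_\nu=x\cdot\nu$, and set
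\[
p_-:=p_{j-1},\quad p_+:=p_j,\quad b:=(p_--p_+)\cdot\nu,\quad h:=\ell/b,\quad\lambda_\pm:=(p_\pm\cdot t-\mu)\ell_j .
\]
By Lemma \ref{l:poly}, for large $\ell$ we have $c\le b\le2\bar\tau$ and $\lambda_\pm\ge\ell$. Put $\lambda:=\lambda_-+\lambda_+$.

For $p=p_\pm$, the set $W$ contains $\pm p$ and $\pm p^\perp$, and hence the disc of radius $|p|/\sqrt2$ about $0$. It thus contains the disc of radius $\kappa:=|p|/\sqrt2-|p_\nu|$ about $p_\nu\nu$. This means that
\begin{equation}\label{e:back}
\tau(x)-p\cdot x\ge\kappa|x|-p_tx_t\quad\text{for all }x.
\end{equation}
By Lemma \ref{l:poly}(iii), $\kappa\ge0$ and $p_t\ge c$. If $W$ is not a square, then $\kappa\ge c$.

The groove is within Hausdorff distance $o(\ell)$ of the segment $I:=[-\ell_jt,\ell_jt]$. We model the cost of a wall near it by
\[
d(x,y):=\min\Big\{\tau(y-x),\ \min_{u,u'\in I}\big[\tau(u-x)+\mu|u-u'|+\tau(y-u')\big]\Big\}.
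\]
The costs of arriving from the previous corner and of leaving towards the next are
\[
\psi^-(x):=\inf_{u\in\R^2}[p_-\cdot u+d(u,x)],\qquad\psi^+(x):=\inf_{u\in\R^2}[d(x,u)-p_+\cdot u].
\]
Finally we define a ray and two quadrants,
\[
\mathcal R:=\{\zeta\nu\ |\ \zeta\ge-h\},\qquad Q^\mp:=\{y\ |\ \pm y_t\le r,\ y_\nu\le r-h\}.
\]

\begin{lemma}\label{l:corner}
For $z\in\mathcal R$ we have $\psi^-(z)+\psi^+(z)\ge-\lambda$. Moreover,
\begin{align*}
\psi^-(z)+d(z,y)+\psi^+(y)&\ge-\lambda+\tfrac45\ell\quad\text{for }y\in Q^-,\\
\psi^-(y)+d(y,z)+\psi^+(z)&\ge-\lambda+\tfrac45\ell\quad\text{for }y\in Q^+.
\end{align*}
\end{lemma}

\begin{proof}
The vectors $\hat p_\pm:=\mu t+(p_\pm\cdot\nu)\nu$ lie in $W$, by convexity. Hence $d(x,y)\ge\hat p\cdot(y-x)$ for either choice $\hat p\in\{\hat p_-,\hat p_+\}$.

Let $y$ be arbitrary, and consider a route which passes through $z$ and then $y$. Suppose that it uses $I$ before $y$, entering it first at $u$. Its cost up to $y$ is then at least
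\[
p_-\cdot u+\hat p\cdot(y-u)\ge-\lambda_-+\hat p\cdot y.
\]
If it does not, that cost is at least $p_-\cdot z+\tau(y-z)$. This quantity is bounded below both by $\hat p_-\cdot y$ and by $bz_\nu+p_+\cdot y$. Similarly, the cost after $y$ is at least $-\lambda_+-\hat p\cdot y$ if the route uses $I$ there, and at least $-p_+\cdot y$ if it does not.

Adding these bounds, the total cost plus $\lambda$ is at least
\[
\begin{cases}
\lambda+bz_\nu\ge\ell&\text{if $I$ is not used,}\\
\lambda_-&\text{if $I$ is used only after $y$,}\\
\lambda_+-(p_+\cdot t-\mu)y_t&\text{if $I$ is used only before $y$,}\\
b|y_\nu|&\text{if $I$ is used both before and after $y$.}
\end{cases}
\]
For $y=z$ all four quantities are non-negative. For $y\in Q^-$ they are at least $\ell-2\bar\tau r=\frac45\ell$. The case of $Q^+$ follows by reversing the orientation.
\end{proof}

\subsection{Activation energy of a closed wall}

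We return to the original coordinates, and write $\mathcal R_j$, $Q_j^\pm$, $d_j$, $\psi_j^\pm$, $b_j$, $h_j$, $\lambda_j$ for the objects attached to $X_j$. For $z=(z_1,\dots,z_M)$ with $z_j\in\mathcal R_j\cap[-N,N]^2$, set
\[
F(z):=\sum_jT(z_j,z_{j+1}),\qquad
F_i(z,y):=\sum_{j\ne i}T(z_j,z_{j+1})+T(z_i,y)+T(y,z_{i+1}).
\]
Note that $F_i(z,y)\ge F(z)$. We write $X=(X_1,\dots,X_M)$.

\begin{proposition}\label{p:energy}
For large $\ell$,
\begin{equation}\label{e:coer}
F(z)\ge F(X)-C\ell+c\sum_j|z_j-X_j|.
\end{equation}
Fix $K>0$. For large $\ell$, if $\max_j|z_j-X_j|\le K\ell$ and $y\in(Q_i^-\cup Q_{i+1}^+)\cap[-N,N]^2$, then
\begin{equation}\label{e:act}
F_i(z,y)\ge F(X)+\ell/2.
\end{equation}
\end{proposition}

\begin{proof}
Go from $X_j$ to the end of groove $j$, then to the beginning of groove $j+1$, and then to $X_{j+1}$. The triangle inequality and (E2)--(E4) give
\begin{equation}\label{e:FX}
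F(X)\le\sum_j(D_j-\lambda_j)+o(\ell).
\end{equation}
Writing $z_j=X_j+\zeta_j\nu_j$, we get from (E2) and (E3)
\[
F(z)\ge\sum_j\big(D_j+b_j\zeta_j-2\delta|\zeta_j|\big)-C\ell.
\]
Since $b_j\zeta_j\ge b_j|\zeta_j|-2\ell$, this proves \eqref{e:coer}.

\medskip

We prove \eqref{e:act} for $y\in Q_i^-$; the other case is the same with the orientation reversed. We may assume that $F_i(z,y)\le F(X)+\ell$. As $T(z_j,z_{j+1})=D_j+O(\ell)$ for all $j$, this gives
\begin{equation}\label{e:near}
T(z_i,y)+T(y,z_{i+1})\le D_i+O(\ell).
\end{equation}
By (E1)--(E3) and \eqref{e:back}, the left-hand side is at least $D_i+\kappa|y-X_i|-2\delta s(y-X_i)-O(\ell)$. If $W$ is not a square, we deduce that $|y-X_i|=O(\ell)$. So in both cases $s(y-X_i)=O(\ell)$.

We now decompose a wall according to its first and last contacts with each groove. An \emph{itinerary} from $x$ to $x'$ is a sequence $x,u_1,u_1',\dots,u_k,u_k',x'$ with $k\ge0$, where each pair $u_l,u'_l$ lies in one groove, and different pairs lie in different grooves. The step from $u_l$ to $u'_l$ costs $T(u_l,u'_l)$, and the other steps are charged according to $T_0$.

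Apply \eqref{e:SL} with $H$ the complement of all the grooves. For $u$ in groove $j$, apply it again from $x'$, with $H=H_j$ the complement of that groove. This gives
\[
g(x,x')\le g_0(x,x')+\sum_j\ \sum_{u,u'\in\text{ groove }j}g_0(x,u)\,g(u,u')\,g_{H_j}(u',x').
\]
Iterating inside $H_j$, we bound $g(x,x')$ by the sum of $e^{-\text{cost}}$ over the $O(\ell^{2M})$ itineraries. Hence some itinerary costs at most $T(x,x')+O(\log\ell)$.

Concatenate such itineraries from $z_i$ to $y$ and from $y$ to $z_{i+1}$. The function $\chi(v):=\tau(v)-p_i\cdot v$ is non-negative and subadditive. By \eqref{e:near}, (E1) and (E3), its sum over the steps of this route is $o(R)$. This has two consequences.
\begin{itemize}
\item Every visited point $x$ has $\chi(x-X_i)+\chi(X_{i+1}-x)=o(R)$. By \eqref{e:back}, $x\cdot t_i\ge-o(R)$ and $x\cdot t_{i+1}\le o(R)$. So $x$ is within $o(R)$ of the sector spanned by $X_i$ and $X_{i+1}$, and only grooves $i$ and $i+1$ can be visited.
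\item A point $x$ visited after groove $i+1$ satisfies
\[
2\tau(x-X_{i+1})=\chi(x-X_{i+1})+\chi(X_{i+1}-x)=o(R).
\]
It is therefore not in groove $i$. It is not $y$ either, since $y\cdot t_i\le r$ while $X_{i+1}\cdot t_i\ge cR$.
\end{itemize}
The route thus consists of a part among $z_i$, $y$ and groove $i$, then one long step, and then a part among groove $i+1$ and $z_{i+1}$. Using (E2) for the long step, and (E1) and (E4) for the others, we find
\[
T(z_i,y)+T(y,z_{i+1})\ge D_i+d_i(z_i,y)+\psi_i^+(y)+\psi_{i+1}^-(z_{i+1})-o(\ell).
\]
The same argument without $y$ gives
\[
T(z_j,z_{j+1})\ge D_j+\psi_j^+(z_j)+\psi^-_{j+1}(z_{j+1})-o(\ell).
\]
Summing and applying Lemma \ref{l:corner} at each corner, we obtain $F_i(z,y)\ge\sum_j(D_j-\lambda_j)+\frac45\ell-o(\ell)$. We conclude with \eqref{e:FX}.
\end{proof}

\subsection{Proof of Proposition \ref{p:trap}}

Let $\Sigma$ be the star formed by the segments $[0,X_j-h_j\nu_j]$, and let $\Sigma^r$ be its closed $r$-neighborhood. Let $S$ be the set of closed faces meeting $\Sigma$. For every $i$,
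\begin{equation}\label{e:incl}
\Sigma^r\subset Q_i^-\cup Q_{i+1}^+ .
\end{equation}
This is clear for the segments $i$ and $i+1$. Any other segment avoids the open sector spanned by $X_i$ and $X_{i+1}$, so its points satisfy $x\cdot t_i\le0$ or $x\cdot t_{i+1}\ge0$. The required bound on their other coordinate follows from Lemma \ref{l:poly}(ii). We check \eqref{e:trap} for this set $S$.

\medskip

\emph{Lower bound on $\pi_N(\cA)$.} Let $E_i$ be the set of edges of $G_N$ which do not meet $Q_i^-\cup Q_{i+1}^+$. By \eqref{e:SL},
\[
g(X_i,X_{i+1})\le g_{E_i}(X_i,X_{i+1})+\sum_yg(X_i,y)\,g(y,X_{i+1}).
\]
The sum runs over the vertices of $[-N,N]^2$ which lie on its boundary or within distance one of the two quadrants. By \eqref{e:act} with $z=X$, and by the choice of $C_0$, it is at most $CN^2e^{-\ell/2}g(X_i,X_{i+1})$. Hence $g_{E_i}(X_i,X_{i+1})\ge\frac12g(X_i,X_{i+1})$.

Let $\mathcal O$ be the event that $X_i$ is joined to $X_{i+1}$ by an open path in $E_i$, for every $i$. The FKG inequality gives $\phi_{G_N}(\mathcal O)\ge2^{-M}e^{-F(X)}$. A path in $E_i$ avoids the half-line $-\R_+\nu_i\subset Q_i^-$. So on $\mathcal O$ the $M$ paths form a closed curve which winds once around the origin. By \eqref{e:incl}, it avoids $\Sigma^r$ and separates it from the exterior.

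The event $\mathcal O$ does not depend on the edges meeting $\Sigma^r$. By \eqref{e:wired} and (E5), with conditional probability at least $1/2$, no vertex of a face of $S$ is connected to sup-distance $r/4$. In that case the closed edges bounding the union of the clusters of these vertices produce a circuit of faces around $S$. This circuit lies in $\Sigma^r$ and belongs to a single bounded cluster of faces. With probability $1/2$ that cluster receives the sign $-$, and then $\cA$ occurs. Therefore
\begin{equation}\label{e:piA}
\pi_N(\cA)\ge2^{-M-2}e^{-F(X)}.
\end{equation}

\medskip

\emph{Upper bound on $\pi_N(\partial\cA)$.} For $\sigma\in\cA$, consider the union of the closed faces not in $\cP$, and its connected component containing $S$. The boundary of this component, traversed with $\cP$ on the right, is a loop $\Gamma$. It avoids $\Sigma$ and winds once around it.

If flipping the face $f$ leads out of $\cA$, then after the flip a plus path joins $S$ to the exterior through $f$. So $\Gamma$ contains an edge of $f$, and either $f\in S$ or a plus path outside $\cP$ joins $S$ to a neighbor of $f$. Hence $\partial\cA\subset\cB_1\cup\cB_2$, where
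\begin{align*}
\cB_1&:=\{\sigma\in\cA\ |\ \Gamma\text{ has a vertex in }\Sigma^r\},\\
\cB_2&:=\{\sigma\in\cA\ |\ \text{some plus path outside $\cP$ has diameter at least }r/2\}.
\end{align*}

On $\cB_1$, the loop $\Gamma$ meets $\mathcal R_1,\dots,\mathcal R_M$ in this cyclic order. For some $i$, it visits a vertex $y\in\Sigma^r$ between the meetings with $\mathcal R_i$ and $\mathcal R_{i+1}$. We round the meeting points to vertices of $\Gamma$, which changes $F_i$ by $O(1)$. Lemma \ref{l:loop} gives
\[
\pi_N(\cB_1)\le C\sum_{i,y,z}e^{-F_i(z,y)},
\]
where $z_j$ runs over the vertices within distance one of $\mathcal R_j$. Fix $i$ and $y$. By \eqref{e:coer}, for large $K$ the terms with $\max_j|z_j-X_j|>K\ell$ add up to at most $e^{-F(X)-\ell}$. There are $O(\ell^M)$ other terms. Each is at most $Ce^{-F(X)-\ell/2}$, by \eqref{e:act} and \eqref{e:incl}. With \eqref{e:piA} we get
\[
\pi_N(\cB_1\,|\,\cA)\le CN^2\ell^Me^{-\ell/2}.
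\]

For $\cB_2$ we condition on $\cP$, which determines $\cA$. The faces adjacent to $\cP$ are minus, and the remaining set $V$ of faces carries the Ising measure with minus boundary condition. The complement of $V$ is connected. So the walls of this measure form an even subgraph of the set of edges of faces of $V$, distributed as in Lemma \ref{l:loop}. A plus path in $V$ of diameter $r/2$ is surrounded by a loop with two vertices at distance at least $r/5$. By that lemma and (E5),
\[
\pi_N(\cB_2\,|\,\cA)\le CN^4e^{-2c_2\ell}.
\]
Since $N\le e^{4\theta\ell}$ and $\theta<c_1/40$, the last two bounds are $o(e^{-c_1\ell})$. This proves \eqref{e:trap}.\qed

\section{Proof of Theorems \ref{th:main1} and \ref{th:main2}}\label{s:final}

We first turn the bottleneck into an estimate on the magnetization. The definition of a trap extends to translates of $\Lambda_N$.

\begin{lemma}\label{l:dyn}
Suppose that a translate of $\Lambda_N$ contained in $\Lambda_L$ is an $\ell$-trap, with associated set $S$. For every boundary condition on $\Lambda_L$, every $f\in S$ and every $t\ge0$,
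\[
\bE^-[\sigma_f(t)]\le-m_f+8N^2te^{-c_1\ell},\qquad\bE^+[\sigma_f(t)]\ge m_f-8N^2te^{-c_1\ell}.
\]
\end{lemma}

\begin{proof}
By spin reversal it is enough to prove the first inequality. By monotonicity we may replace the process by the dynamics in the trap, with plus boundary condition, started from $\pi_N(\cdot\,|\,\cA)$. Couple it with the chain whose jumps out of $\cA$ are suppressed, for which this law is stationary. The two processes differ before time $t$ with probability at most $t|\Lambda_N|\pi_N(\partial\cA\,|\,\cA)\le4N^2te^{-c_1\ell}$.

Given $\cP$ with $\cP\cap S=\emptyset$, the face $f$ is either minus or lies in a finite domain with minus boundary condition. Hence $\pi_N(\sigma_f\,|\,\cA)\le-m_f$.
\end{proof}

Fix $a>0$. We choose $\theta<\theta_0$, set $\ell:=(\log L)/(25\theta)$, and take $N\le L^{4/25}$ from Proposition \ref{p:trap}. If $\theta$ is small enough, then for large $L$
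\begin{equation}\label{e:small}
8N^2L^ae^{-c_1\ell}\le L^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main1}]
The box $\Lambda_L$ contains $cL^{42/25}$ translates of $\Lambda_N$ with disjoint edge sets. Independently, each is an $\ell$-trap with probability at least $L^{-17/25}$. The probability that none of them is a trap is at most $e^{-cL}$. So almost surely $\Lambda_L$ contains a trap for all large $L$.

We next find a face of its set $S$ whose magnetization is not too small. If no face of $S$ lies in an infinite cluster of faces, then $S$ is surrounded by an open circuit, of diameter at least $\ell$. By Lemma \ref{l:decay}, the averaged $\phi$-probability that such a circuit surrounds some face of $\Lambda_L$ is at most $CL^2e^{-c\ell}$. Here $c$ does not depend on $\theta$, so this bound is summable in $L$ when $\theta$ is small. By Markov's inequality and the Borel--Cantelli lemma, almost surely $\sum_{f\in S}m_f\ge1/2$ for all large $L$. In particular $m^*>0$, and some $f\in S$ has $m_f\ge1/L$.

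For this face, Lemma \ref{l:dyn} and \eqref{e:small} give
\[
\bE^+[\sigma_f(L^a)]-\bE^-[\sigma_f(L^a)]\ge1/L
\]
for every $\xi$. On the other hand, every configuration has probability at least $e^{-CL^2}$. By the spectral theorem the left-hand side is thus at most $2\exp(CL^2-L^a/\Tr(L,\xi))$. We conclude that almost surely $\inf_\xi\Tr(L,\xi)\ge cL^{a-2}$ for all large $L$. Since $a$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main2}]
All but a vanishing fraction of the faces of $\Lambda_L$ are at distance more than $N$ from its boundary. For such a face $f$, consider the translation which maps $[0,1]^2$ to $f$. By Proposition \ref{p:trap}, the image of $\Lambda_N$ is an $\ell$-trap with probability $1-o(1)$. Lemma \ref{l:dyn} and \eqref{e:small} then give $\bbE\,\bE^-[\sigma_f(L^a)]\le-m^*+o(1)$, uniformly in $f$.

For the reverse inequality, fix $k$. Near $f$, the process dominates the dynamics in a translate of $\Lambda_k$ with minus initial and boundary conditions. The averaged mean spin of the latter at $f$ converges to its equilibrium value as $L^a\to\infty$. This value tends to $-m^*$ as $k\to\infty$.
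\end{proof}

\appendix

\section{Covering clusters by thin tubes}

A curve of linear length is nearly straight at one of a bounded number of scales. The next lemma is an elementary form of this principle, for which see \cite{Jon90}.

\begin{lemma}\label{l:tubes}
There is an absolute constant $C$ such that, for all integers $B\ge2$ and $k\ge B^{B^2}$, one can find families $\cU_j$ of edge sets, $0\le j<B^2$, with the following properties.
\begin{enumerate}[(i)]
\item $\log|\cU_j|\le CkB^{-j-1}\log B$, and $|U|\le CkB^j$ for $U\in\cU_j$.
\item For every connected set of at most $k$ vertices containing $0$, some $U\in\bigcup_j\cU_j$ contains all its incident edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a multiple $n\in[2k,3k]$ of $B^{B^2}$. A set as in (ii) is the range of a walk $x_0=0,\dots,x_n$ with steps of length at most one. The \emph{slopes at level $j$} are the vectors $B^{-j}(x_{(i+1)B^j}-x_{iB^j})$. Let $\mathcal E_j\in[0,1]$ be the mean of their squared norms. This sequence is non-increasing, so $\mathcal E_j-\mathcal E_{j+1}\le B^{-2}$ for some $j<B^2$.

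Cut the walk into $nB^{-j-1}$ blocks of $B^{j+1}$ steps. Let $V_i$ be the variance of the $B$ slopes at level $j$ in block $i$. The mean of the $V_i$ is $\mathcal E_j-\mathcal E_{j+1}$. Hence the integers $d_i:=\lceil B\sqrt{V_i}\,\rceil\le B$ have mean at most $2$. By the Cauchy--Schwarz inequality, block $i$ stays within $(d_i+1)B^j$ of its chord.

Round the endpoints of the chords to $B^j\Z^2$. Let $U$ consist of the edges lying within $(d_i+3)B^j$ of the $i$-th rounded chord, for some $i$. It contains all edges incident to the walk, and
\[
|U|\le C\sum_iB^{j+1}(d_i+3)B^j\le CkB^j.
\]
For each block there are at most $CB^3$ choices of $d_i$ and of the rounded increment. This gives the bound on $|\cU_j|$.
\end{proof}

\section{Loops through prescribed points}\label{s:loops}

\begin{proof}[Proof of Lemma \ref{l:loop}]
We consider trails equipped with an initial direction. At each step the three possible edges are ordered as right, straight, left. Let $\Delta(\gamma)$ consist of the edges of $\gamma$ and of those which, at some step, precede the edge taken. Call $\gamma$ \emph{admissible} if no step uses an edge of $\Delta(\gamma')$, where $\gamma'$ is the part of $\gamma$ before that step. For an admissible trail in $G$, set
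\[
q_G(\gamma):=\prod_{e\in\gamma}w_e\cdot\frac{Z_{G\setminus\Delta(\gamma)}(\emptyset)}{Z_G(\emptyset)}.
\]
If $\gamma$ is the concatenation of $\gamma_1$ and $\gamma_2$, with $\gamma_2$ inheriting the last direction of $\gamma_1$, then
\begin{equation}\label{e:mult}
q_G(\gamma)=q_G(\gamma_1)\,q_{G\setminus\Delta(\gamma_1)}(\gamma_2).
\end{equation}

For $\gamma$ from $x$ to $y$, the number $Z_G(\emptyset)q_G(\gamma)$ is the total weight of the $\eta\subset G$ with $\partial\eta=\{x\}\triangle\{y\}$ and $\eta\cap\Delta(\gamma)=\gamma$. Consider two distinct admissible trails with the same initial direction, both stopped at their first arrival at $y$ (first return, if $x=y$). At the first step where they differ, one of them takes an edge which the other excludes. So the corresponding sets of $\eta$ are disjoint, and the sum of $q_G$ over such trails is at most $g_G(x,y)$.

A trail arrives at $y$ at most twice, and $g_G(y,y)=1$. By \eqref{e:mult}, the sum of $q_G$ over all admissible trails from $x$ to $y$ with a given initial direction is therefore at most $3g(x,y)$, for every $G$. This includes the empty trail when $x=y$.

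Now start a loop $\gamma$ of $\eta$ at its visit to $z_1$, with the direction of its last edge as initial direction. It is admissible and $\eta\cap\Delta(\gamma)=\gamma$. A given $\gamma$ is thus a loop with probability at most $q_G(\gamma)$. We cut $\gamma$ at $z_2,\dots,z_k$, apply \eqref{e:mult}, and sum over the pieces from the last to the first. There are four initial directions, and the lemma follows.
\end{proof}

\end{document}
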